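\documentclass[11pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\calG}{\mathcal{G}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sos}{SoS}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\begin{document}

\title{Sum-of-Squares Lower Bounds for Cuts in Random and Large-Girth Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that on a sparse random graph of average degree $d$, regular or Erd\H{o}s--R\'enyi, the Sum-of-Squares relaxation of \textsc{MaxCut} typically has value $\frac12+(1+o_d(1))/\sqrt d$ at every level up to a constant multiple of the number of vertices. This is the spectral bound, whereas the true optimum is about $\frac12+0.763/\sqrt d$. The result settles a conjecture of Ghosh, Jeronimo, Jones, Potechin, and Rajendran; to our knowledge it was previously known only up to degree four. It follows from two deterministic theorems. One turns a vector solution with locally supported coordinates into a Sum-of-Squares solution, provided that the vectors are realized by suitable random variables. The other realizes the non-backtracking walk vectors of Banks and Trevisan by random signs. We also obtain linear-degree lower bounds for edge expansion, independent sets, and coloring.
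\end{abstract}

\tableofcontents

\newpage

\section{Introduction}

The maximum cut of a sparse random graph is a basic test of whether certifying an optimum is harder than finding one. Fix a large constant $d$, and let $G=(V,E)$ be either a uniformly random $d$-regular graph on $n$ vertices or a sample from the Erd\H{o}s--R\'enyi model $\calG(n,d/n)$. Dembo, Montanari, and Sen \cite{DMS} showed that with high probability the best cut contains a fraction
\[
  \frac12+\frac{\mathsf P_*+o_d(1)}{\sqrt d}
\]
of the edges, where $\mathsf P_*\approx0.7632$ is the Parisi constant. In the regular case such a cut can be found efficiently. El Alaoui, Montanari, and Sellke \cite{AMS} gave an algorithm under a hypothesis on the Sherrington--Kirkpatrick model, and that hypothesis has since been proved \cite{Lop,Chen}.

In the \emph{certification} problem we must instead prove an upper bound on the maximum cut of the graph at hand. The least eigenvalue, or the Goemans--Williamson semidefinite program \cite{GW}, certifies a fraction
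\[
  \frac12+\frac{1+o_d(1)}{\sqrt d};
\]
see \cite{Fri,MS}. No polynomial-time algorithm is known to lower the constant $1$, and Bandeira, Banks, Kunisky, Moore, and Wein \cite{BBKMW} give evidence that none exists.

The strongest general candidate is the Sum-of-Squares (SoS) hierarchy. Say that a real function on a finite product space $\prod_{v\in V}\Omega_v$ has \emph{degree} at most $q$ if it is a sum of functions that each depend on at most $q$ coordinates. For even $D$, a \emph{degree-$D$ pseudoexpectation} is a linear functional $\pE$ on functions, with $\pE1=1$ and $\pE f^2\ge0$ whenever $f$ has degree at most $D/2$. The best bound on the cut fraction that degree-$D$ SoS can certify is
\begin{equation}\label{eq:sos}
  \sos_D(G)=\max_{\pE}\ \frac1{|E|}\sum_{uv\in E}\pE\,\frac{1-x_ux_v}{2},
\end{equation}
where $\pE$ ranges over degree-$D$ pseudoexpectations on $\{\pm1\}^V$. This is a semidefinite program of size $n^{O(D)}$. It is the Goemans--Williamson program when $D=2$, it is nonincreasing in $D$, and it is exact when $D=2n$.

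Montanari and Sen \cite{MS} determined \eqref{eq:sos} on sparse random graphs for $D=2$. Mohanty, Raghavendra, and Xu \cite{MRX} proved that on random regular graphs $D=4$ gives the same constant, and we know of no such result at a higher degree. For the dense analogue, the Sherrington--Kirkpatrick model, the degree-four bounds of \cite{KB,MRX} were extended to degree $n^{\delta}$ by Ghosh, Jeronimo, Jones, Potechin, and Rajendran \cite{GJJPR}. They conjectured that degree $n^\delta$ likewise fails to improve the spectral constant for \textsc{MaxCut} on random $d$-regular graphs.

Our main theorem proves this conjecture, in both random graph models and with linear degree in place of $n^\delta$.

\begin{theorem}\label{thm:main}
For every $\epsilon>0$ there are $d_0$ and $C$ with the following property. Fix $d\ge d_0$, and let $G$ be a random $d$-regular graph on $n$ vertices or $G\sim\calG(n,d/n)$. With probability $1-o_n(1)$, for every even $D$ with $2\le D\le n/d^{C}$,
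\[
  \frac12+\frac{1-\epsilon}{\sqrt d}\ \le\ \sos_D(G)\ \le\ \frac12+\frac{1+\epsilon}{\sqrt d}.
\]
\end{theorem}

\noindent The upper bound is the known one for $D=2$, and our contribution is the lower bound. It says that no level of the hierarchy of subexponential size closes a fixed fraction of the gap between $1$ and $\mathsf P_*$.

\section{Roadmap and Results}

High-degree lower bounds for problems of this kind have been proved by pseudocalibration, followed by norm estimates for many random matrices \cite{GJJPR,JPRTX,KPX}. At constant $d$ these estimates lose factors that grow with $D$, and Theorem \ref{thm:main} has no room for such a loss.

We start instead from the degree-two solution of Banks and Trevisan \cite{BT}. On a graph of large girth they give each vertex $v$ a vector whose $u$th coordinate is proportional to the square root of the probability that a non-backtracking walk goes from $v$ to $u$. The signs alternate with distance, and the vector is cut off at a fixed depth. In a $d$-regular graph the coordinate at distance $\ell$ is roughly proportional to $(-1)^\ell d^{-\ell/2}$, and neighboring unit vectors have inner product close to $-2/\sqrt d$. Each coordinate is used only by the vertices of one small subtree, and this locality is what we carry up the hierarchy.

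A \emph{field} on $G$ consists of a finite probability space $(\Omega_v,\mu_v)$ of full support for each vertex, and a coupling $\mu_{uv}$ of $\mu_u$ and $\mu_v$ for each edge. There need not be a joint distribution with these marginals. The field has \emph{range $R$} if each $L^2(\mu_v)$ has an orthonormal basis $\{1\}\cup\{\phi_{v,p}:p\in P_v\}$, indexed by a set $P_v$ of \emph{labels}, such that
\begin{enumerate}
\item[(F1)] for each edge $uv$, $\E_{\mu_{uv}}[\phi_{u,p}\phi_{v,p'}]$ is $1$ if $p=p'$ and $0$ otherwise;
\item[(F2)] for each label $p$, the set $V_p=\{v:p\in P_v\}$ induces a connected subgraph containing no path with $R$ edges.
\end{enumerate}
Thus \emph{every} mean-zero function of the state at $v$ is a vector with locally supported coordinates.

Call $G$ \emph{$(N,R)$-sparse} if it has girth at least $10R$ and every set $U$ of at most $N$ vertices spans at most $(1+\frac1{20R})|U|$ edges. Our first deterministic result is that on such a graph, SoS mistakes a field of range $R$ for a probability distribution.

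\begin{theorem}\label{thm:lift}
Let $G$ be $(N,R)$-sparse and carry a field of range $R$. For every even $D$ with $2\le D\le N/(250R^2)$, there is a degree-$D$ pseudoexpectation $\pE$ on $\prod_v\Omega_v$ such that:
\begin{enumerate}
\item[(a)] its marginal is $\mu_v$ on each vertex, $\mu_{uv}$ on each edge, and $\mu_u\otimes\mu_v$ on each pair at distance at least $R$;
\item[(b)] if $uv\in E$ and $h:\Omega_u\times\Omega_v\to\mathbb R$ vanishes on the support of $\mu_{uv}$, then $\pE[hf]=0$ for every $f$ of degree at most $D$.
\end{enumerate}
\end{theorem}

\noindent This theorem belongs to a line of lower bounds for constraints that support pairwise independent distributions \cite{Gri,Sch,BGMT,BCK,KMOW}. We take the use of closures and of a local Gram--Schmidt process from Barak, Chan, and Kothari \cite{BCK} and from Kothari, Mori, O'Donnell, and Witmer \cite{KMOW}. Their theorems give nothing for cuts, since an edge with independent uniform endpoints is cut only half of the time. Conditions (F1) and (F2) allow correlation between neighbors while keeping the orthogonalization local.

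Second, we realize the non-backtracking vectors by $\pm1$-valued functions of a field.

\begin{theorem}\label{thm:field}
For every $\epsilon>0$ there are $R$ and $\Delta_0$ with the following property. Let $\Delta\ge\Delta_0$ be an integer, let $G$ have maximum degree at most $\Delta$ and girth at least $10R$, and give each edge a sign $J_{uv}\in\{\pm1\}$. Then $G$ carries a field of range $R$, with mean-zero functions $\sigma_v:\Omega_v\to\{\pm1\}$, such that
\[
  J_{uv}\,\E_{\mu_{uv}}[\sigma_u\sigma_v]\ge\frac{2-\epsilon}{\sqrt\Delta}\qquad\text{for every }uv\in E.
\]
\end{theorem}

\noindent The inner product of a Banks--Trevisan vector with independent noise can be computed one layer at a time, by passing non-backtracking messages. The outcome is nearly Gaussian, and rounding it to a sign loses a factor $2/\pi$. The incremental algorithms of \cite{Mon,AMS} round gradually and lose only $\mathsf P_*$. Our construction is incremental too, but a field of bounded range only needs the messages entering a vertex to be \emph{pairwise} independent. This fixes the mean and variance of their sum, and still lets us confine the sum to an interval barely long enough to hold that variance. Rounding then costs almost nothing.

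The two theorems have several further consequences. Girth alone implies a weaker form of sparsity, which gives a bound with no randomness.

\begin{corollary}\label{cor:girth}
For every $\epsilon>0$ there are $c>0$, $g_0$, and $\Delta_0$ such that the following holds for $\Delta\ge\Delta_0$. If $G$ has maximum degree at most $\Delta$ and girth $g\ge g_0$, then $\sos_D(G)\ge\frac12+\frac{1-\epsilon}{\sqrt\Delta}$ for all even $D$ with $2\le D\le e^{cg}$.
\end{corollary}

\noindent On the non-bipartite Ramanujan graphs of \cite{LPS}, with large fixed degree, the spectral constant therefore persists up to a power of $n$. Reversing the signs $J_{uv}$ treats edge expansion. Friedman's theorem \cite{Fri} certifies $e(S,\bar S)\ge(d-2\sqrt{d-1}-o_n(1))|S||\bar S|/n$ for all sets $S$ in a random regular graph, and the constant $2$ is again the limit.

\begin{corollary}\label{cor:expansion}
For every $\epsilon>0$ and all sufficiently large $d$, there is $c>0$ such that with high probability a random $d$-regular graph has a pseudoexpectation of degree at least $cn$, over sets $S\subseteq V$, with
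\[
  \pE\,e(S,\bar S)<\bigl(d-(2-\epsilon)\sqrt d\,\bigr)\,\pE\,\frac{|S||\bar S|}{n}.
\]
\end{corollary}

A simpler field handles hard constraints. A degree-$D$ \emph{pseudo-coloring} with $k$ colors is a degree-$D$ pseudoexpectation on $[k]^V$ with $\pE[\mathbf 1\{c_u=c_v\}f]=0$ for every edge $uv$ and every $f$ of degree at most $D$. A \emph{pseudo-independent set} is defined in the same way on $\{0,1\}^V$, with the constraints $x_ux_v=0$, and its size is $\pE\sum_vx_v$.

\begin{corollary}\label{cor:color}
For every $d\ge3$ there is $c>0$ such that with high probability a random $d$-regular graph has, at degree at least $cn$, a pseudo-independent set of size $(1-o_n(1))\,n/(\lceil\sqrt d\,\rceil+1)$ and a pseudo-coloring with $\lceil\sqrt d\,\rceil+2$ colors.
\end{corollary}

\noindent For comparison, Kothari, Potechin, and Xu \cite{KPX} construct pseudo-independent sets in $\calG(n,d/n)$ of size of order $n/(\sqrt d\,D^4)$. That falls below the true independence number once $D$ exceeds about $d^{1/8}$.

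After some combinatorial preliminaries in \S\ref{sub:prelim}, we prove Theorem \ref{thm:lift} in \S\ref{sub:lift} and Theorem \ref{thm:field} in \S\ref{sub:field}. Theorem \ref{thm:main} is deduced in \S\ref{sub:main}, and the corollaries in \S\ref{sub:cor}.

\subsection{Optimality and the Spectral Bound}

The degree in Theorem \ref{thm:main} is optimal up to a factor depending on $d$ and $\epsilon$, because degree $2n$ is exact. Some error term is also necessary. Let $A$ be the adjacency matrix of a $d$-regular graph, suppose that $A+\lambda I\succeq0$, and let $\delta$ be the distance from $\lambda$ to the nearest integer. For $x\in\{\pm1\}^V$,
\[
  x^\top(A+\lambda I)x\ \ge\ \frac{\|(A+\lambda I)x\|^2}{d+\lambda}\ \ge\ \frac{\delta^2n}{d+\lambda}.
\]
Each coordinate of $(A+\lambda I)x$ involves $d+1$ variables, so both inequalities have SoS proofs of degree $2d+2$. Bounded degree can therefore improve the spectral bound by a lower-order term.

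Corollary \ref{cor:color} has the right order in $d$, but its constant is a factor of two away from the spectral one. It reaches the Kesten--Stigum threshold $d\approx k^2$ for $k$ colors, while the vector chromatic number is known to fail up to $d\approx4k^2$ \cite{BKM,BT}. We do not close that gap.

\begin{question}
Do $d$-regular graphs of large girth carry fields of bounded range that describe independent sets of density $(2-o_d(1))/\sqrt d$?
\end{question}

\section{Proofs}

\subsection{Notation and Sparsity Preliminaries}\label{sub:prelim}

For a vertex set $X$, write $E(X)$ for the set of edges inside $X$, and $e(X)=|E(X)|$. For an edge set $F$, write $V(F)$ for the set of its endpoints. The set of neighbors of $v$ is $\partial v$. Paths have distinct vertices. In this subsection and the next, $G$ is $(N,R)$-sparse.

Let $S\subseteq V$ and $F\subseteq E$. A vertex is \emph{plain} if it lies outside $S$ and has degree two in $F$. We call $F$ \emph{$S$-taut} if no vertex outside $S$ has degree one in $F$, and $F$ contains no path with $R$ edges whose interior vertices are all plain.

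The union of two $S$-taut sets is $S$-taut. Indeed, a vertex of degree one in the union has degree one in one of the two sets. If a path has plain interior in the union, then whichever set contains its first edge must contain the whole path, again with plain interior.

\begin{lemma}\label{lem:count}
Let $F$ be a nonempty $(X\cup T)$-taut set with no edge inside $X$. Put $U=V(F)\setminus X$, $i=|U\cap T|$, and $\xi=|F|-|U|$, and let $j$ be the number of edges of $F$ that meet $X$. Cutting $F$ at its non-plain vertices divides it into at most $3\xi+2i-j$ paths, each with fewer than $R$ edges.
\end{lemma}

\begin{proof}
Cycles have length at least $10R$, so by tautness each cycle in $F$ has at least two non-plain vertices. The pieces are therefore paths, and tautness bounds their length. Suppose that there are $s$ pieces, and $b$ vertices in $U\setminus T$ of degree at least three. Suppressing plain vertices does not change $|F|-|U|$, so $\xi=s-i-b$. Counting the ends of the pieces gives $2s\ge3b+i+j$. Eliminating $b$ gives $s\le3\xi+2i-j$.
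\end{proof}

Call an edge set \emph{small} if it has at most $N/4$ edges, and let $\widehat S$ be the union of all small $S$-taut sets.

\begin{lemma}\label{lem:hull}
If $|S|\le N/(12R)$, then $\widehat S$ is $S$-taut and $|\widehat S|\le3R|S|$.
\end{lemma}

\begin{proof}
Let $F$ be a nonempty $S$-taut set with at most $N/2$ edges. It has at most $N$ vertices, so sparsity gives
\[
  \xi=|F|-|V(F)|\le\frac{|V(F)|}{20R}\le\frac{|F|}{10R}.
\]
Lemma \ref{lem:count} with $X=\emptyset$ and $T=S$ yields $|F|\le\frac3{10}|F|+2R|S|$, and hence $|F|\le3R|S|\le N/4$. In particular the union of two small $S$-taut sets is small and $S$-taut. The lemma follows by induction.
\end{proof}

A vertex set $X$ is \emph{closed} if $e(X\cup U)-e(X)\le(1+\frac1{10R})|U|$ for every $U$ disjoint from $X$ with $|X\cup U|\le N$.

\begin{lemma}\label{lem:closed}
Every $S$ with $|S|\le N$ lies in a closed set $X$ with $|X|\le22R|S|$.
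\end{lemma}

\begin{proof}
Choose $X$ to maximize $e(X)-(1+\frac1{10R})|X|$ among supersets of $S$ of size at most $N$. It is closed by maximality. Sparsity, and comparison with $S$ itself, give
\[
  -\frac{|X|}{20R}\ \ge\ e(X)-\Bigl(1+\frac1{10R}\Bigr)|X|\ \ge\ -\Bigl(1+\frac1{10R}\Bigr)|S|.\qedhere
\]
\end{proof}

\subsection{Theorem \ref{thm:lift}: Local Coordinates and Gram--Schmidt}\label{sub:lift}

Let $\psi_{uv}\ge0$ be the density of $\mu_{uv}$ with respect to $\mu_u\otimes\mu_v$. Condition (F1) says that
\begin{equation}\label{eq:psi}
  \psi_{uv}-1=\sum_{p\in P_u\cap P_v}\phi_{u,p}\,\phi_{v,p}.
\end{equation}
Below, $\int$ denotes integration against $\bigotimes_v\mu_v$. For $H\subseteq E$, put $\Psi_H=\prod_{e\in H}\psi_e\ge0$. We define
\[
  \pE f=\sum_{F\text{ small}}\ \int f\prod_{e\in F}(\psi_e-1),
\]
which is linear in $f$. Truncated expansions of this kind also underlie \cite{KMOW}.

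Suppose that $f$ depends only on the coordinates in $S$. If $v\notin S$ has degree one in $F$, then integrating over $\Omega_v$ kills the term of $F$. If $v_0,\dots,v_\ell$ is a path in $F$ with plain interior, then by \eqref{eq:psi}, integrating over its interior replaces its factors by
\begin{equation}\label{eq:path}
  \sum_{p\in P_{v_0}\cap\dots\cap P_{v_\ell}}\phi_{v_0,p}\,\phi_{v_\ell,p}.
\end{equation}
By (F2) this sum is empty when $\ell=R$. So only $S$-taut sets contribute, and expanding $\Psi_H$ shows that
\begin{equation}\label{eq:local}
  \pE f=\int f\,\Psi_H\qquad\text{for every small }H\supseteq\widehat S.
\end{equation}

Since $\widehat\emptyset=\emptyset$ by Lemma \ref{lem:hull}, we have $\pE1=1$. If $|S|\le2$, then $\widehat S$ has at most $6R$ edges, so it is a forest with all its leaves in $S$. It is thus empty, or a path with fewer than $R$ edges joining the two vertices of $S$. By the girth assumption, for adjacent vertices such a path can only be the edge itself. Now \eqref{eq:local} gives (a).

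For (b), we may assume that $f$ depends on at most $D$ coordinates. Let $S$ consist of these together with $u$ and $v$. Then $H=\widehat S\cup\{uv\}$ is small, and $h\Psi_H=0$.

It remains to prove positivity. Put $q=D/2\le N/(500R^2)$. A \emph{monomial} is a product $g=\prod_{t\in T}\phi_{t,p_t}$ over a set $T$ of distinct vertices. We call $T$ its \emph{support}, $|T|$ its \emph{order}, and the multiset $\{p_t:t\in T\}$ its \emph{type}. The monomials supported in a set span the functions of that set, so those of order at most $q$ span the functions of degree at most $q$. The next lemma says that conditioning on a closed set either preserves the type of a monomial or lowers its order.

\begin{lemma}\label{lem:project}
Let $X$ be closed with $|X|\le22Rq$, and let $g$ be a monomial of order at most $q$. There is a function $g^X$ such that
\[
  \pE[fg]=\int f\,g^X\,\Psi_{E(X)}\qquad\text{for every $f$ depending only on $X$.}
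\]
It is a linear combination of monomials supported in $X$, each of which has smaller order than $g$ or the same type as $g$. If $g=1$, then $g^X=1$.
\end{lemma}

\begin{proof}
Let $T$ be the support of $g$, and let $S=X\cup T$. Lemma \ref{lem:hull} gives $|\widehat S|\le69R^2q$, and sparsity gives $e(X)\le44Rq$. Hence $H=\widehat S\cup E(X)$ is small. Apply \eqref{eq:local}, keep the factor $\Psi_{E(X)}$, and expand the rest. We obtain the required identity with
\[
  g^X=\sum_F g_F,\qquad g_F=\int g\prod_{e\in F}(\psi_e-1)\ d\bigotimes_{v\notin X}\mu_v,
\]
where $F$ runs over the $S$-taut subsets of $H\setminus E(X)$.

Fix such an $F$. Let $U$ be the vertex set of a connected component of $(V(F),F)-X$, and let $F_U$ consist of the edges of $F$ that meet $U$. Then $F_U$ is $S$-taut, and we use the notation $i,j,\xi$ of Lemma \ref{lem:count} for it. Connectedness gives $|F_U|\ge|U|-1+j$, that is, $j\le\xi+1$. We claim that
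\begin{equation}\label{eq:claim}
  \text{either $j<i$, or $i=j=1$ and $F_U$ is a path from a vertex of $T$ to $X$.}
\end{equation}

Suppose first that $\xi\ge1$. Then $|U|<|F_U|\le R(3\xi+2i)$. Since $X$ is closed and $|X\cup U|\le N$,
\[
  \xi\le\frac{|U|}{10R}\le\frac{3\xi+2i}{10}.
\]
Thus $7\xi\le2i$, and $j\le2\xi<i$. Suppose next that $\xi\le0$. Then $j\le1$, and the number of pieces in Lemma \ref{lem:count} is at least $1$ and at most $2i-j$. So $i\ge1$, and if $i=j$ there is exactly one piece. This proves \eqref{eq:claim}.

In particular every component meets $T$. When $g=1$, therefore, only $F=\emptyset$ occurs and $g^X=1$.

In general $g_F$ depends only on the vertices of $X$ that lie in $T$ or in $V(F)$. Summing over components, their number is at most
\[
  |T\cap X|+\sum j\ \le\ |T\cap X|+\sum i\ \le\ |T|.
\]
If this number is less than $|T|$, then $g_F$ is a combination of monomials of smaller order. Otherwise equality holds throughout. Then each $t\in T\setminus X$ is joined by its own path to a vertex $t'\in X\setminus T$, these vertices $t'$ are distinct, and $F$ has no other edges. By \eqref{eq:path}, integrating along the path replaces $\phi_{t,p_t}$ by $\phi_{t',p_t}$ or by zero. So $g_F$ is zero or a monomial of the same type as $g$.
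\end{proof}

Let $\mathcal L$ be the space of functions of degree at most $q$, with the symmetric bilinear form $\langle f,g\rangle=\pE[fg]$. Call $f\in\mathcal L$ \emph{null} if $\langle f,g\rangle=0$ for all $g\in\mathcal L$.

Two monomials in $\mathcal L$ of the same type differ by a null function. To see this, note that if $uv$ is an edge in $V_p$, then (F1) gives $\E_{\mu_{uv}}(\phi_{u,p}-\phi_{v,p})^2=0$. So (b) applies to $h=\phi_{u,p}-\phi_{v,p}$. Since each $V_p$ is connected, we can turn one monomial into the other by moving one factor at a time across one edge.

List the finitely many types of monomials in $\mathcal L$ by increasing size, breaking ties arbitrarily. Let $\mathcal L_r$ be the span of the monomials of the first $r$ types. We show by induction that the form is positive semidefinite on $\mathcal L_r$. This is clear for $\mathcal L_1$, the constants.

Let $f$ be a monomial of the $(r+1)$st type. By Lemma \ref{lem:closed}, its support lies in a closed set $X$ with $|X|\le22Rq$. By Lemma \ref{lem:project} with $g=1$, on functions of $X$ the functional $\pE$ is integration against the probability density $\Psi_{E(X)}$. Let $\mathcal W$ be the span of the monomials of the first $r$ types that are supported in $X$. Choose $w\in\mathcal W$ so that $f'=f-w$ is orthogonal to $\mathcal W$ with respect to this density. Then $\langle f',f'\rangle\ge0$.

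If $g$ is any monomial of one of the first $r$ types, Lemma \ref{lem:project} gives $g^X\in\mathcal W$, and hence $\langle f',g\rangle=0$. So $f'$ is orthogonal to all of $\mathcal L_r$. As $\mathcal L_{r+1}$ is spanned by $\mathcal L_r$, $f'$, and null functions, the form is positive semidefinite on $\mathcal L_{r+1}$. This completes the proof of Theorem \ref{thm:lift}. \qed

\subsection{Theorem \ref{thm:field}: Non-backtracking Messages of Signs}\label{sub:field}

Fix $\alpha\in(0,1)$ and an integer $m\ge2$, to be chosen in terms of $\epsilon$, and set $R=2m+1$. We begin with the coupling used for rounding.

\begin{lemma}\label{lem:couple}
Fix $K$, and let $\Delta$ be sufficiently large in terms of $K$ and $\alpha$. Let $\theta_1,\dots,\theta_\Delta$ take at most $K$ distinct values, all with $\bigl||\theta_i|-\alpha\bigr|\le2/\sqrt\Delta$, and let $\sigma\in\{\pm1\}$. There are pairwise independent random signs $\tau_1,\dots,\tau_\Delta$ with $\E\tau_i=\theta_i$ such that, with probability one,
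\[
  \alpha\,\Bigl|\,\sigma+\frac1{\sqrt\Delta}\sum_i(\tau_i-\theta_i)\Bigr|\le1.
\]
\end{lemma}

\begin{proof}
Group the indices by the value of $\theta_i$. Let group $j$ have size $n_j$ and common value $\vartheta_j$, and let $S_j$ be the sum of $\tau_i-\theta_i$ over the group. We will choose the law of $(S_j)_j$, and then place the signs uniformly at random within each group, independently across groups. By exchangeability, the $\tau_i$ have the right means and are uncorrelated as soon as
\begin{equation}\label{eq:moments}
  \E S_j=0,\qquad \E S_j^2=v_j:=n_j(1-\vartheta_j^2),\qquad \E S_jS_{j'}=0\quad(j\ne j').
\end{equation}
Uncorrelated signs are pairwise independent, so it is enough to arrange \eqref{eq:moments} and the stated bound.

The possible values of $S_j$ form an arithmetic progression of step two. For large $\Delta$ it extends at least $n_j(1-\alpha)/2$ on either side of zero. The \emph{quiet law} is the mean-zero law on the nearest possible values on either side of zero, and has variance $q_j\le1$. If $2<A,B\le n_j(1-\alpha)/2$, then the mean-zero law on the two extreme possible values in $[-A,B]$ has variance at least $(A-2)(B-2)$. Mixing it with the quiet law, we obtain
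\begin{equation}\label{eq:interval}
  \text{mean-zero laws on $[-A,B]$ with every variance in $[1,(A-2)(B-2)]$.}
\end{equation}

If $n_j\le\Delta^{1/3}$, give $S_j$ the law that it has for independent signs. If $\Delta^{1/3}<n_j\le\Delta^{2/3}$, use \eqref{eq:interval} with $A=B=2\sqrt{n_j}$ and variance $v_j$. In both cases $|S_j|\le2\Delta^{1/3}$, and we sample $S_j$ independently of everything else.

Call the remaining groups \emph{large}. There is at least one, because $K\Delta^{2/3}<\Delta$. Pick one large group at random, taking group $j$ with probability $\pi_j\ge n_j/\Delta$ proportional to $n_j$. Given this choice, sample the sums of the large groups independently, using the quiet law for those not picked. If group $j$ is picked, we want it to have mean zero and the variance $v_j'$ defined by $\pi_jv_j'+(1-\pi_j)q_j=v_j$. This number satisfies
\[
  1\le v_j\le v_j'\le\frac{v_j}{\pi_j}\le(1-\alpha^2+o_\Delta(1))\,\Delta.
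\]
Take
\[
  A=(\alpha^{-1}+\sigma)\sqrt\Delta-2K\Delta^{1/3},\qquad B=(\alpha^{-1}-\sigma)\sqrt\Delta-2K\Delta^{1/3}.
\]
Both are of order $\sqrt\Delta$, which is $o(n_j)$, and $(A-2)(B-2)=(\alpha^{-2}-1-o_\Delta(1))\Delta$. Since $\alpha^{-2}-1>1-\alpha^2$, the desired law exists on $[-A,B]$ by \eqref{eq:interval}.

Given the choice of group, the $S_j$ are independent with mean zero, and their variances average to $v_j$. So \eqref{eq:moments} holds. The groups not picked contribute at most $2K\Delta^{1/3}$ in absolute value. Hence $\sum_jS_j$ lies between $-(\alpha^{-1}+\sigma)\sqrt\Delta$ and $(\alpha^{-1}-\sigma)\sqrt\Delta$, as required.
\end{proof}

\paragraph{The construction.}
Attach infinite trees to $G$ to make it $\Delta$-regular, and give the new edges arbitrary signs. This creates no cycles, and no new paths between the original vertices. A field of range $R$ on the enlarged graph therefore restricts to one on $G$, and we may assume that $G$ is $\Delta$-regular.

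For $0\le s\le m$ we define finitely valued random variables $Y_v^s$ for vertices and $Y_{uv}^s$ for edges. Each is defined on its own probability space and contains copies of earlier ones. In particular $Y_v^s$ contains a sign $\sigma_v^s$ and a copy of $Y_{vw}^{s-1}$ for each $w\in\partial v$. To start, $Y_{uv}^{-1}$ is constant and $Y_v^0=\sigma_v^0$ is a uniform sign.

\medskip\noindent\emph{Edge step.} Let $Y_{uv}^s=(Y_u^s,Y_v^s)$, where the two entries share the same copy of $Y_{uv}^{s-1}$ and are conditionally independent given it. Define the \emph{prediction} and the \emph{message}
\[
  \theta^s_{u\to v}=\E[\sigma_u^s\mid Y_{uv}^{s-1}],\qquad a^s_{u\to v}=\sigma_u^s-\theta^s_{u\to v}\qquad(s\ge1),
\]
and put $a^0_{u\to v}=0$.

\medskip\noindent\emph{Vertex step.} Let $Y_v^{s+1}=\bigl((Y_{vw}^s)_{w\in\partial v},\,\sigma_v^{s+1}\bigr)$. Here each $Y_{vw}^s$ has the law already defined, they all share the same copy of $Y_v^s$, and they are \emph{pairwise} conditionally independent given it. The new sign is drawn with conditional mean
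\begin{equation}\label{eq:update}
  \E\bigl[\sigma_v^{s+1}\mid(Y_{vw}^s)_{w\in\partial v}\bigr]=\alpha\Bigl(\sigma_v^s+\frac1{\sqrt\Delta}\sum_{w\in\partial v}J_{vw}\,a^s_{w\to v}\Bigr).
\end{equation}

\medskip
We must show that the coupling in the vertex step can be chosen so that the right side of \eqref{eq:update} lies in $[-1,1]$. For $s=0$, the conditionally independent coupling works.

Suppose that $Y_v^{s+1}$ has been defined. By the edge step, the law of $Y_w^s$ given $Y_v^s$ is its law given $Y_{vw}^{s-1}$, so $\E[a^s_{w\to v}\mid Y_v^s]=0$. Pairwise conditional independence then gives $\E[a^s_{w'\to v}\mid Y_{vw}^s]=0$ for $w'\ne w$. Therefore
\begin{equation}\label{eq:theta}
  \theta^{s+1}_{v\to w}=\alpha\Bigl(\sigma_v^s+\frac{J_{vw}\,a^s_{w\to v}}{\sqrt\Delta}\Bigr).
\end{equation}
It follows by induction that for $s\ge1$, all predictions at time $s$ lie in a single set of at most $4^s$ numbers. This set is symmetric about zero, and its elements have absolute value within $2/\sqrt\Delta$ of $\alpha$.

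Now let $1\le s<m$, and condition on $Y_v^s$. This fixes $\sigma_v^s$ and the conditional means $J_{vw}\theta^s_{w\to v}$ of the signs $\tau_w=J_{vw}\sigma_w^s$. Couple these signs by Lemma \ref{lem:couple}, with $K=4^m$. Then sample each $Y_{vw}^s$ from its law given $Y_v^s$ and $\tau_w$, independently over $w$. The result has the right marginals, is pairwise conditionally independent, and keeps \eqref{eq:update} in $[-1,1]$. This completes the recursion.

Our field takes $\mu_v$ to be the law of $Y_v^m$ and $\mu_{uv}$ to be the law of $Y_{uv}^m$. We set $\sigma_v=\sigma_v^m$. By \eqref{eq:update}, $\E\sigma_v=\alpha^m\E\sigma_v^0=0$.

\begin{lemma}\label{lem:range}
This field has range $2m+1$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the subdivision of $G$, whose nodes are the vertices and edges of $G$. Write $Z_v^{2s}=Y_v^s$ and $Z_e^{2s+1}=Y_e^s$, and take all variables at negative times to be constant. The two steps then have a common description. For a node $x$, the variable $Z_x^t$ contains $Z_y^{t-1}$ for each neighbor $y$ of $x$ in $\Gamma$. These all contain the same copy of $Z_x^{t-2}$, and are pairwise independent given it.

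Let $\mathcal H_x^t$ be the space of mean-zero functions of $Z_x^t$. We have isometric inclusions $\mathcal H_x^{t-2}\subseteq\mathcal H_y^{t-1}\subseteq\mathcal H_x^t$. Pairwise conditional independence makes the spaces $\mathcal H_y^{t-1}\ominus\mathcal H_x^{t-2}$ mutually orthogonal, so
\begin{equation}\label{eq:decomp}
  \mathcal H_x^t=\mathcal H_x^{t-2}\ \oplus\ \bigoplus_{y\sim x}\bigl(\mathcal H_y^{t-1}\ominus\mathcal H_x^{t-2}\bigr)\ \oplus\ \mathcal I_x^t,
\end{equation}
where $\mathcal I_x^t$ is the remaining orthogonal complement. Choose an orthonormal basis of $\mathcal I_x^t$, and give each of its elements a new label, \emph{born at} $(x,t)$.

We claim that for $t\le2m+1$, the space $\mathcal H_x^t$ has an orthonormal basis indexed by the labels born at those $(z,r)$ with $r+\dist_\Gamma(z,x)\le t$, and that the inclusions preserve labelled basis elements. Assume this for earlier times. A label of $\mathcal H_y^{t-1}$ that is missing from $\mathcal H_x^{t-2}$ has $r+\dist_\Gamma(z,y)\le t-1$ and, by parity, $r+\dist_\Gamma(z,x)\ge t$. Hence $r+\dist_\Gamma(z,x)=t$, and $y$ is the neighbor of $x$ on a geodesic to $z$. Conversely, every label with $z\ne x$ and $r+\dist_\Gamma(z,x)=t$ arises in this way. The geodesic is unique by the girth assumption, so different neighbors $y$ contribute disjoint sets of labels. The claim now follows from \eqref{eq:decomp}.

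Let $P_v$ be the set of labels of $\mathcal H_v^{2m}$. For an edge $uv$, the bases of $\mathcal H_u^{2m}$ and $\mathcal H_v^{2m}$ are parts of the one orthonormal basis of $\mathcal H_{uv}^{2m+1}$, which gives (F1). If $p$ is born at $(z,r)$, then $V_p$ is the set of vertices within $\Gamma$-distance $2m-r$ of $z$. By the girth assumption it induces a tree in $G$ of diameter at most $2m$, which gives (F2).
\end{proof}

\paragraph{The correlation on an edge.}
Let $\rho_s=J_{uv}\E[\sigma_u^s\sigma_v^s]$ under the law of $Y_{uv}^s$. Given $Y_{uv}^s$, the signs $\sigma_u^{s+1}$ and $\sigma_v^{s+1}$ are independent, with means given by \eqref{eq:theta}. Given $Y_{uv}^{s-1}$, the two messages on the edge are independent with mean zero, so $\E[a^s_{u\to v}a^s_{v\to u}]=0$. Multiplying out the two means, we find
\[
  \rho_{s+1}=\alpha^2\Bigl(\rho_s+\frac{\E[\sigma_u^sa^s_{u\to v}]+\E[\sigma_v^sa^s_{v\to u}]}{\sqrt\Delta}\Bigr).
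\]
We have $\rho_0=\rho_1=0$. For $s\ge1$,
\[
  \E[\sigma_u^sa^s_{u\to v}]=1-\E(\theta^s_{u\to v})^2\ \ge\ \omega:=1-\bigl(\alpha+2/\sqrt\Delta\bigr)^2.
\]
Consequently
\[
  \rho_m\ \ge\ \frac{2\omega}{\sqrt\Delta}\sum_{r=1}^{m-1}\alpha^{2r}\ =\ \frac2{\sqrt\Delta}\cdot\frac{\omega}{1-\alpha^2}\cdot(\alpha^2-\alpha^{2m}).
\]
Choose $\alpha$ close to $1$, then $m$ large, and finally $\Delta_0$ large. The right side is then at least $(2-\epsilon)/\sqrt\Delta$, and Theorem \ref{thm:field} is proved. \qed

\begin{remark}
Take all $J_{uv}=-1$, and let $\zeta_u^r$ be the difference between $\sigma_u^r$ and its conditional mean in \eqref{eq:update}. Subtracting \eqref{eq:theta} gives the non-backtracking recursion
\[
  a^{s+1}_{v\to w}=\zeta_v^{s+1}-\frac{\alpha}{\sqrt\Delta}\sum_{w'\in\partial v\setminus\{w\}}a^s_{w'\to v},
\]
and unrolling it yields
\[
  \sigma_v=\alpha^m\sigma_v^0+\sum_{r=1}^m\alpha^{m-r}\sum_{u:\,\dist(u,v)\le m-r}\Bigl(\frac{-1}{\sqrt\Delta}\Bigr)^{\dist(u,v)}\zeta_u^r.
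\]
Up to normalization, the inner sum pairs the noise $\zeta^r$ with the vector of \cite{BT} at depth $m-r$. Lemma \ref{lem:couple} is what allows this linear expression to take only the values $\pm1$.
\end{remark}

\subsection{Theorem \ref{thm:main}}\label{sub:main}

We first check that random graphs are sparse in our sense. This is a standard first-moment calculation.

\begin{lemma}\label{lem:sparse}
Fix $R$ and $d\ge3$, and let $N=\lfloor n(2e^2d)^{-20R-1}\rfloor$. In either random graph model, with high probability every set $U$ of at most $N$ vertices spans at most $(1+\frac1{20R})|U|$ edges, and there are at most $\log n$ cycles of length less than $10R$.
\end{lemma}

\begin{proof}
For regular graphs we work in the configuration model, which is simple with probability bounded away from zero. In both models, any $t\le dn/4$ prescribed pairs of vertices are all adjacent with probability at most $(2d/n)^t$.

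Put $\gamma=1/(20R)$. For $u\le N$, let $t=\lfloor(1+\gamma)u\rfloor+1$. The expected number of $u$-sets with $t$ adjacent pairs is at most
\[
  \Bigl(\frac{en}u\Bigr)^u\Bigl(\frac{eu^2}{2t}\Bigr)^t\Bigl(\frac{2d}n\Bigr)^t
  \le(e^2d)^u\Bigl(\frac{edu}n\Bigr)^{\gamma u}
  \le2^{-u}\Bigl(\frac uN\Bigr)^{\gamma u}.
\]
The sum over $u\le N$ tends to zero by dominated convergence. The expected number of cycles shorter than $10R$ is bounded in $n$, so Markov's inequality gives the second statement.
\end{proof}

Let $R$ be given by Theorem \ref{thm:field}, and set $\Delta=\lceil d+d^{2/3}\rceil$. Form $G'$ from $G$ by deleting one edge from each cycle shorter than $10R$, and every edge at a vertex of degree greater than $\Delta$. In $\calG(n,d/n)$, the sum of the degrees exceeding $\Delta$, divided by $n$, converges in probability to $\E[W\mathbf 1\{W>\Delta\}]$ with $W\sim\mathrm{Poisson}(d)$. This is $o_d(1)$. So for large $d$, with high probability we delete at most $n$ edges, $|E|=(1+o_n(1))dn/2$, and $G'$ is $(N,R)$-sparse.

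Apply Theorem \ref{thm:field} to $G'$ with all $J_{uv}=-1$, and then Theorem \ref{thm:lift}. Substituting $x_v=\sigma_v$ does not raise degrees, so we obtain a pseudoexpectation on $\{\pm1\}^V$ of any even degree $D\le N/(250R^2)$. This range includes all $D\le n/d^C$ for a suitable $C=C(\epsilon)$.

Each edge of $G'$ contributes at least $\frac12+(1-\epsilon/2)/\sqrt\Delta$ to the sum in \eqref{eq:sos}. Each deleted edge contributes a nonnegative amount, since $(1-x_ux_v)/2=(x_u-x_v)^2/4$. Hence, for large $d$,
\[
  \sos_D(G)\ \ge\ \frac12+\frac{1-\epsilon/2}{\sqrt\Delta}-\frac3d\ \ge\ \frac12+\frac{1-\epsilon}{\sqrt d}.
\]

For the upper bound it is enough to take $D=2$. The matrix $M=(\pE x_ux_v)_{u,v}$ is positive semidefinite with unit diagonal, and the objective in \eqref{eq:sos} equals $\frac12-\langle A,M\rangle/(4|E|)$. In the regular model, Friedman's theorem \cite{Fri} states that with high probability the least eigenvalue of $A$ is at least $-2\sqrt{d-1}-o_n(1)$. For $\calG(n,d/n)$, Montanari and Sen \cite{MS} prove that with high probability the maximum of $\langle\frac dn\mathbf 1\mathbf 1^\top-A,M\rangle$ over all such $M$ is $(2+o_d(1))\sqrt d\,n$, and we have $\langle\mathbf 1\mathbf 1^\top,M\rangle\ge0$. In both cases $-\langle A,M\rangle\le(2+o_d(1))\sqrt d\,n$, which finishes the proof. \qed

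\subsection{Corollaries}\label{sub:cor}

\begin{proof}[Proof of Corollary \ref{cor:girth}]
Let $R$ be given by Theorem \ref{thm:field}. Alon, Hoory, and Linial \cite{AHL} show that a graph of girth at least $g$ and average degree $\delta\ge2$ has at least $(\delta-1)^{\lfloor g/2\rfloor-1}$ vertices. Apply this to induced subgraphs of $G$. When $g\ge10R$, it shows that $G$ is $(N,R)$-sparse for every $N\le(1+\frac1{10R})^{\lfloor g/2\rfloor-1}$. Now use Theorem \ref{thm:field} with all $J_{uv}=-1$, followed by Theorem \ref{thm:lift}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:expansion}]
Delete one edge from each short cycle. Apply Theorem \ref{thm:field} with $\Delta=d$, all $J_{uv}=+1$, and $\epsilon/2$ in place of $\epsilon$, and then apply Theorem \ref{thm:lift}. Encode $S$ by the signs $x_v=\sigma_v$. Since $|\pE x_ux_v|\le1$ for all $u$ and $v$, the deleted edges contribute at most $\log n$, and
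\[
  \pE\,e(S,\bar S)\le\frac n4\bigl(d-(2-\epsilon/2)\sqrt d\,\bigr)+\log n.
\]
By Theorem \ref{thm:lift}(a), $\pE x_ux_v=0$ whenever $u$ and $v$ are at distance at least $R$ in the remaining graph. Therefore
\[
  \pE\,\frac{|S||\bar S|}n=\frac n4-\frac1{4n}\pE\Bigl(\sum_vx_v\Bigr)^2=\frac n4-O_{d,R}(1),
\]
and the corollary follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:color}]
Put $k=\lceil\sqrt d\,\rceil+1\ge3$ and $R=2d+1$. We first construct a field on any graph of maximum degree at most $d$ and girth at least $10R$. Fix a proper coloring with $d+1$ colors and orient each edge toward its larger color, so that directed paths have at most $d$ edges. Orderings of this kind were used for polynomial calculus lower bounds in \cite{CRNPR}.

Following the orientation, define $Y_v=(c_v,(Y_w)_{w\to v})$ as follows. Choose $c_v$ uniformly from $[k]$. Shuffle a list containing $k-1$ copies of each of the other $k-1$ colors. The list has length $(k-1)^2\ge d$, so we may deal its first entries to the in-neighbors $w$ of $v$ as their colors $c_w$. Finally, sample each $Y_w$ from its law given $c_w$, independently over $w$.

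Two entries of the list agree with probability
\[
  \frac{k-2}{(k-1)^2-1}=\frac1k,
\]
and their joint law is invariant under permutations of the colors. So the entries are uniform and pairwise independent. Hence the $Y_w$ have their correct laws and are pairwise independent.

Let $\mu_v$ be the law of $Y_v$. For an edge $w\to v$, let $\mu_{wv}$ be the joint law of $Y_v$ and its entry $Y_w$. On its support, $c_w\ne c_v$. The mean-zero functions of the different entries $Y_w$ form orthogonal subspaces. We take the union of their labelled bases, and complete it with new labels born at $v$. A label born at $u$ then appears exactly at the vertices reachable from $u$. By the girth assumption, distinct in-neighbors have disjoint label sets, and each $V_p$ induces a tree of diameter at most $2d$. The field thus has range $R$.

Now let $G$ be a random $d$-regular graph satisfying Lemma \ref{lem:sparse}. Two cycles shorter than $10R$ cannot share a vertex or be joined by an edge, since their union would have $u<20R$ vertices and at least $u+1$ edges. Choosing one vertex from each such cycle therefore gives an independent set $I$ with $|I|\le\log n$, and $G-I$ is $(N,R)$-sparse.

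Theorem \ref{thm:lift} gives a pseudo-coloring of $G-I$ with $k$ colors, of degree linear in $n$, in which every vertex has a uniform color. Giving $I$ one further color yields the pseudo-coloring of $G$. The indicators $x_v=\mathbf 1\{c_v=1\}$ form a pseudo-independent set of size $(n-|I|)/k$.
\end{proof}

\end{document}
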